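# Existence of special Lagrangian submanifolds in compact Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Calabi–Yau threefold with $b_1=0$, with any complex structure and any Ricci-flat Kähler metric, contains closed embedded special Lagrangian submanifolds. They realise a multiple of every rational class in an open cone of $H_3$, their phases are dense, and they can be chosen to equidistribute. In higher dimensions we obtain immersions with only transverse double points. Both results follow from a Kodaira-type theorem: a smooth, strictly positive, closed special Lagrangian current in a rational graded Lagrangian class is a limit of normalised special Lagrangian submanifolds.

## 1. Introduction

Throughout, $(M,\omega,\Omega)$ is a compact connected Ricci-flat Kähler manifold of complex dimension $m\ge3$ with a parallel holomorphic volume form. It is normalised so that $\Omega|_P=e^{i\theta}\mathrm{vol}_P$ on each oriented Lagrangian plane $P$, and $\theta$ is called the *phase* of $P$. A Lagrangian of constant phase is *special*. It minimises volume in its homology class [HL].

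**Previous results.** The gluing theory of Joyce [J], recently sharpened by Imagi [I], turns singular special Lagrangians into smooth ones, and McLean's theorem [M] deforms them. Both need a compact special Lagrangian to start from, and these are scarce. Apart from flat and hyperkähler constructions, the known ones come from antiholomorphic involutions [B] or from metrics near a degeneration. The latter include the vanishing spheres of Hein–Sun [HS], the torus fibres of Li [Li], and the examples of Chiu–Lin [CL] in collapsing threefolds. The variational approach of Schoen–Wolfson and the flow approach of Thomas–Yau have not given a general existence theorem; see the introduction of [CL]. To my knowledge it was not known whether an arbitrary Calabi–Yau threefold, or even an arbitrary smooth quintic, contains a single special Lagrangian cycle.

**Theorem A.** *Let $m=3$ and $b_1(M)=0$. There is an open cone $\mathcal C\subset H_3(M;\mathbb R)$, containing the Poincaré duals of all the forms $\mathrm{Re}(c\,\Omega)$ with $c\neq0$, such that every rational class in $\mathcal C$ has a positive multiple represented by a closed, connected, embedded special Lagrangian.*

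In particular, embedded special Lagrangians span $H_3(M;\mathbb Q)$, and their phases are dense in the circle. If $M$ is rigid, every nonzero rational class has a multiple represented by one.

Let $\Lambda$ be the space of pairs $(P,\theta)$, where $P$ is an oriented Lagrangian tangent plane of $M$ and $\theta\in\mathbb R$ is a lift of its phase. Each level set of $\theta$ is an $SU(m)/SO(m)$-bundle over $M$ and carries a natural probability measure $\mu_\theta$. A *graded Lagrangian* is a closed immersed Lagrangian $L$, possibly disconnected, with a lift to $\Lambda$. Let $V_L$ be the push-forward of its volume to $\Lambda$.

**Theorem B.** *Suppose $[\omega]$ is a real linear combination of rational $(1,1)$-classes. This holds for every Kähler class if the holonomy is $SU(m)$. Then for each $\theta$ there are closed connected immersed special Lagrangians $\Sigma_j$, with phases tending to $\theta$, such that $V_{\Sigma_j}/\mathrm{Vol}(\Sigma_j)\to\mu_\theta$. Their only self-intersections are transverse double points, and they are embedded if $m=3$.*

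Call $\alpha\in H_m(M;\mathbb R)$ *positive* if there is a measure $V=p\,\mu_\theta$, with $p$ smooth and strictly positive, such that the current $\Theta\mapsto\int\Theta(P)\,dV$ is closed and represents $\alpha$. Let $\Gamma\subset H_m(M;\mathbb Q)$ be the subspace of classes having a positive multiple represented by a graded Lagrangian. Every special Lagrangian has its class in $\Gamma$.

**Theorem C.** *Let $\alpha\in\Gamma$ be positive, with $V$ and $\theta$ as above. There are positive integers $N_j$ and closed connected immersed special Lagrangians $\Sigma_j$ of phase $\theta$ with*
$$[\Sigma_j]=N_j\alpha,\qquad V_{\Sigma_j}/N_j\to V\ \text{ weakly}.$$
*Their only self-intersections are transverse double points, and they are embedded if $m=3$.*

We control neither $N_j$ nor the topology or Hamiltonian isotopy class of $\Sigma_j$. So these results do not settle the Thomas–Yau or SYZ conjectures.

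**Method.** In §3 we construct Lagrangians of uniformly small phase by soft arguments, with no control on their geometry. We then superpose very many perturbed copies of one of them. At a small scale this looks like a dense collection of flat sheets, which we join by Lawlor necks arranged along expander graphs (§4). Varying the neck sizes transfers phase between sheets, and an ambient symplectomorphism removes the local average of the phase. The resulting linear estimate (§5) does not depend on the geometry of the original Lagrangian, and this lets us solve the equation exactly (§6). Self-intersections are treated in §7.

Solving an equation after many connected sums is an idea of Taubes [Ta]. Using neck parameters to cancel obstructions follows Kapouleas [K]. Section 3 is related to work on prescribed Gauss measures by Burago–Ivanov [BI] and De Rosa–Lei–Young [DLY].

## 2. Theorem C implies Theorems A and B

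Recall that an $m$-form vanishes on all Lagrangian planes exactly when its primitive part is zero.

The fibrewise barycentre of $\mu_\theta$ is an $SU(m)$-invariant primitive $m$-vector, namely a positive multiple of the metric dual of $\mathrm{Re}(e^{-i\theta}\Omega)$. So $\mu_\theta$ defines a closed current, of class $\alpha_\theta$. The positive multiples of the $\alpha_\theta$ are the Poincaré duals of the nonzero forms $\mathrm{Re}(c\,\Omega)$.

**Lemma 2.1.** *Every primitive class $\alpha$ near $\alpha_\theta$ is positive, with a measure $V$ that tends to $\mu_\theta$ as $\alpha\to\alpha_\theta$.*

*Proof.* The complex primitive forms vanishing on all planes of phase $\theta$ form an $SU(m)$-module. The spaces of primitive $(p,m-p)$-forms, $0<p<m$, are nontrivial, irreducible and pairwise non-isomorphic. None lies in this module, since it is $U(m)$-invariant and would then vanish on all Lagrangian planes. Hence the planes of phase $\theta$ span all primitive $m$-vectors killed by $\mathrm{Im}(e^{-i\theta}\Omega)$.

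Let $\tau$ be the $m$-vector field corresponding to the harmonic Poincaré dual of $\alpha$. It is pointwise primitive and $\Omega(\tau)$ is constant. So $\tau$ lies pointwise in the span of the planes of a fixed phase $\theta'$ near $\theta$, and is close to their barycentre. It is therefore the barycentre of $p\,\mu_{\theta'}$, where $p-1$ is a small smooth function, linear in the $m$-vector $P$. ∎

**Lemma 2.2.** *(a) If $m=3$ and $b_1=0$, then $\Gamma=H_3(M;\mathbb Q)$. (b) Under the hypothesis of Theorem B, $\alpha_\theta\in\Gamma\otimes\mathbb R$.*

*Proof.* Choose linearly independent integral classes whose real span contains $[\omega]$, of type $(1,1)$ in case (b). Let $B\to M$ be the corresponding principal torus bundle. Let $Z$ be its fibre product with the bundle of phase-zero planes, and $\xi\to Z$ the tautological $m$-plane bundle.

We claim that $\Gamma$ contains the image of $H_m(Z;\mathbb Q)$. Apply the Pontryagin–Thom construction and the rational stable Hurewicz theorem to the Thom spectrum of $-\xi$. A multiple of any class is then represented by a closed oriented manifold $L\to Z$ with $TL$ stably isomorphic to $\xi$. Let $f:L\to M$ be the composite. Then $f^*[\omega]=0$, and $TL\otimes\mathbb C\cong f^*TM$ stably as $SU$-bundles. They are isomorphic as $SU(m)$-bundles because $SU/SU(m)$ is $2m$-connected. This gives a Lagrangian monomorphism $TL\to TM$ of phase zero.

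By the Gromov–Lees h-principle [G, §3.4.2], a Lagrangian monomorphism covering a map with $f^*[\omega]=0$ is homotopic to the differential of a Lagrangian immersion. The phase of that immersion is null-homotopic, which proves the claim.

(a) The Gysin sequence, applied one circle at a time, shows that $b_1$ stays zero and that $H_3(B;\mathbb Q)\to H_3(M;\mathbb Q)$ is onto. The fibre $SU(3)/SO(3)$ of $Z\to B$ is a simply connected rational homology $5$-sphere, so $H_3(Z;\mathbb Q)=H_3(B;\mathbb Q)$.

(b) The bundle $Z$ has a connection with curvature of type $(1,1)$. Extend the invariant fibre volume form to a form $v$ on $Z$ that kills horizontal vectors. Then $dv$ is the contraction of $v$ with the curvature, so $dv\wedge\Omega=0$. The closed forms $v\wedge\mathrm{Re}(c\,\Omega)$ are Poincaré dual to classes that project to nonzero multiples of the duals of $\mathrm{Re}(c\,\Omega)$. ∎

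Classes in $\Gamma$ are primitive. Theorems A and B therefore follow from these two lemmas and Theorem C.

From now on fix $\alpha$ and $V$ as in Theorem C, and rotate $\Omega$ so that $V$ has phase zero. Put $\Psi=\mathrm{Im}\,\Omega$, and let $\tau$ be the smooth $m$-vector field representing the current of $V$.

## 3. Lagrangians of small phase

Let $\mathcal S=\{\theta=0\}\subset\Lambda$, and define $\mathrm{pr}:\Lambda\to\mathcal S$ by $\mathrm{pr}(P,\theta)=e^{-i\theta/m}P$. We often regard planes as unoriented, since the value of $\theta$ determines the orientation. Let $s(P,\theta)=(P,\theta+\pi)$, which reverses orientation.

For a compact interval $I$, let $\mathcal M(I)$ be the set of weak limits of $V_{L_j}/N_j$, where $L_j$ is graded, $[L_j]=N_j\alpha$, and *all* phases of $L_j$ lie within $o(1)$ of $I$. This set is weakly closed.

**Proposition 3.1.** $V\in\mathcal M(\{0\})$.

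### Smearing and markers

Choose functions $H_i$ whose 2-jets span at every point, and let $\phi_a$ be the time-one flow of $\sum a_iH_i$. For $|a|\le\eta$ small, $\phi_a$ acts on $\Lambda$, commutes with $s$, and changes $\theta$ by $O(\eta)$. Each map $a\mapsto\phi_a z$ is a submersion to $\Lambda$.

Fix a smooth probability density on $\{|a|<\eta\}$ with compact support. Let $K$ be the corresponding average of varifold push-forwards, so that $KV_L$ is the average of the $V_{\phi_aL}$. The operator $K$ has a smooth kernel, so it turns weak convergence into smooth convergence of densities. Also $Kv\to v$ as $\eta\to0$.

A *sample* of $L$ is a disjoint union $\phi_{a_1}L\sqcup\dots\sqcup\phi_{a_l}L$, where the $a_i$ equidistribute as $l\to\infty$. Its measure, divided by $l$, tends to $KV_L$.

Given a compact $Y\subset L$, choose a maximal $h$-separated set of *markers* in $Y$. Give their images in a sample the weight $h^m/l$. As $l\to\infty$ they become distributed with a smooth density on $\Lambda$. Up to an error tending uniformly to zero with $h$, this density lies between $cK(V_L|_{\mathrm{int}Y})$ and $CK(V_L|_Y)$, where $c,C>0$ depend only on $m$. Cutting the space into tiny cells and counting gives the following facts.

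- A family of density at least $p_1+p_2$ contains disjoint subfamilies of densities $p_1$ and $p_2$.
- Two families of equal density can be paired, with $o(l)$ exceptions, so that partners are arbitrarily close.
- If one family on $\mathcal S$ has everywhere strictly smaller density than another, each of its members can be given its own arbitrarily close partner.

We choose $\eta$, $j$, $h$, $l$ in this order. In units of $h$ the sheets become flat, so we describe surgeries on planes in $\mathbb C^m$. They are transplanted by Darboux charts that flatten the sheets and tend to isometries. This changes phases by $o(1)$.

For a plane curve $\gamma$, the Lagrangian
$$L_\gamma=\{\gamma(t)x: x\in S^{m-1}\subset\mathbb R^m\}$$
has phase $\arg(\gamma^m)'$.

**Lemma 3.2.** *Let $v,\nu\ge0$ be measures, with $(1+s)\nu$ supported in $\{\theta\in I\}$. Then $v\in\mathcal M(I)$ if and only if $v+(1+s)\nu\in\mathcal M(I)$.*

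*Proof.* The curve $\gamma(t)=\cos t\,(1+i\epsilon\sin t)$, $|t|\le\pi/2$, gives a flattened Whitney sphere with phases in $[-C\epsilon,\pi+C\epsilon]$. As $\epsilon\to0$ it tends to a disc counted once with phase $0$ and once with phase $\pi$. Tiny copies of it are null-homologous, and positive rational combinations of their measures approximate $(1+s)\nu$. This proves "only if".

Conversely, let $v+(1+s)\nu=\lim V_{L_j}/N_j$. Mark a maximal $5h$-separated subset of $L_j$. The marker density divided by $N_j$ is at least $c(1+s)K\nu-o(1)$. So in a sample we can form disjoint pairs of markers $(z,z')$, with $z'$ arbitrarily close to $sz$ and with the $z$ of normalised density close to $cK\nu$.

In units of $h$, perturb the two sheets by $o(1)$ so that they coincide on a disc of radius $3/2$. Replace the two discs by $L_\gamma$, where $\gamma$ comes in along the real axis from $3/2$, turns round at $1$ inside a thin strip, and returns. Take $\arg\gamma'$ within $o(1)$ of $[0,\pi]$. This preserves the homology class and the phase range, and up to small error it deletes two unit discs.

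In the limit we get $v+(1-c')(1+s)\nu\in\mathcal M(I)$, with $c'\in(0,1)$ depending only on $m$. Iterate and use closedness. ∎

**Lemma 3.3.** *$V\in\mathcal M(I)$ for some $I$.*

*Proof.* Choose a graded $L_0$ of class $N_0\alpha$. A *test sphere* is a null-homologous graded Lagrangian sphere whose phase has oscillation at most $2m\pi+2$ and takes some value in $[0,2\pi)$. Up to regrading, test spheres are closed under reversal of orientation.

We claim that if a smooth function $F$ on $\Lambda$ satisfies $F\circ s=-F$ and integrates to zero over all test spheres, then
$$\int F\,dV=N_0^{-1}\int F\,dV_{L_0}.\tag{3.1}$$

In a small Darboux chart, consider the sphere $\{(x,\nabla u(x)+yx):|x|^2+y^2=\rho^2\}$. Each open hemisphere is transverse to the vertical Lagrangian distribution. So its phase differs from the phase of that distribution by a function with values in an interval of length $m\pi$. It is therefore a test sphere, and remains one when the potential of the upper hemisphere is varied with compact support. Hence the integral of $F$ over a gradient graph is invariant under compactly supported variations.

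Rescaling at the origin shows that the frozen integrand is a null Lagrangian in $\nabla^2u$. By [BCO, Theorem 4.1] it is an affine combination of minors of $\nabla^2u$. Thus, locally on the oriented Lagrangian Grassmannian, $F$ is the restriction of a unique primitive $m$-form. By connectedness it is the restriction of a single smooth form $\Phi$ on $M$.

Write $d\Phi=\omega\wedge\beta$. The first variation gives $\int_DdH\wedge\beta=0$ for small Lagrangian discs $D$ and compactly supported $H$. So $d\beta$ vanishes on Lagrangian planes. It is also primitive, since $\omega\wedge d\beta=0$. Hence $d\beta=0$. By hard Lefschetz $\beta=d\beta'$, and then $\Phi-\omega\wedge\beta'$ is a closed form restricting to $F$. This proves (3.1).

For a compactly supported signed measure $\mu$, let $\bar\mu$ be the restriction of $\sum_{k\in\mathbb Z}(-s)^k\mu$ to $\{0\le\theta<\pi\}$. Apply the claim to the smooth functions $K^*F$, with $F$ bounded and $F\circ s=-F$. The Hahn–Banach theorem in $L^1$ gives test spheres $S_i$ and positive rationals $q_i$ such that
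$$v=K\Big(V_{L_0}/N_0+\sum q_iV_{S_i}\Big)\quad\text{satisfies}\quad\|\overline{v-KV}\|<\eta .$$
By sampling, $v\in\mathcal M(I)$ for an interval $I\supset[-1,2\pi]$ independent of $\eta$.

Since $s\equiv-1$ modulo $1+s$, we can write
$$v-KV=(1+s)(\nu_+-\nu_-)+e,$$
with $\nu_\pm\ge0$, $\|e\|<\eta$, and all terms supported in $\{\theta\in I\}$. We may take $e\ge0$, by replacing its negative part $-e_-$ with $se_-$. Lemma 3.2, used in both directions, gives $KV+e\in\mathcal M(I)$. Let $\eta\to0$. ∎

**Lemma 3.4.** *Let $v\in\mathcal M([A_-,A])$ be supported in $\{\theta\le B\}$, where $A_-\le B<A<B+\pi$. Suppose $v\ge c\mu_B$ for some $c>0$. Then $v\in\mathcal M([A_-,B])$. The symmetric statement holds for the lower endpoint.*

*Proof.* By a diagonal argument there is a least admissible $A$. Suppose it exceeds $B$. Fix $\zeta>0$ so small that the differences between phases within $2\zeta$ of $A$ and phases within $2\zeta$ of $B$ lie in a compact subset of $(0,\pi)$.

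On $L_j$ take *source* markers in $\{\theta\ge A-\zeta\}$ and *partner* markers in $\{|\theta-B|\le\zeta\}$. After division by $N_j$, the source density tends uniformly to zero. The partner density, projected to $\mathcal S$, is bounded below. So in a sample each source $z=(P,\theta_1)$ has its own partner $z'$, with $\mathrm{pr}(z')$ arbitrarily close to $e^{i\pi/m}\mathrm{pr}(z)$. After an arbitrarily small perturbation, the partner sheet passes through the source with some phase $\theta_1-\beta$ and with tangent plane $e^{i(\pi-\beta)/m}P$.

Work in units of $h$, with $P=\mathbb R^m$. Choose a radial function $G(r)$, smooth for $r>0$, with $G=0$ for $r\ge3$, $\Delta G\le0$ for $r>0$, and $\Delta G=-1$ for $0<r\le2$. Then $G'>0$ on $(0,2]$. Let $\chi$ be a cutoff equal to $0$ within $1/10$ of the sources and to $1$ beyond $1/5$. Put
$$U=\chi\sum_zG(|x-z|)+C_0\sum_zG(10|x-z|).$$
For a large constant $C_0$ we have, away from the sources, $\Delta U\le0$ everywhere and $\Delta U\le-1$ within distance $2$ of a source. Within $1/10$ of a source, $U$ is radial. Beyond distance $1/20$ from the sources, the graph of $\lambda\nabla U$ has phase $\theta_1+\lambda\Delta U+O(\lambda^2)$.

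Over $1/20\le r\le1/10$ this graph is $L_\gamma$ with $\gamma=r+i\lambda U'(r)$. The curve $w=\gamma^m$ lies in the upper half-plane at height $O(\lambda)$, and $\arg w'\in[-C\lambda,-\lambda/2]$. Continue $w$ backwards from $r=1/20$ along its tangent line until it meets the ray $\arg w=\pi-\beta$, and then outwards along that ray. Round off the junctions. The new part avoids $0$ and has $\arg w'\in[-\beta,-\lambda/3]$. The ray is exactly the partner plane, with phase $\theta_1-\beta$. So we have joined the two sheets by a neck with phases in $[\theta_1-\beta,\theta_1-\lambda/3]$.

On a curved sheet, first do this surgery near each source using only the second sum in $U$. Then apply the time-$\lambda$ Hamiltonian flow of the first sum, extended constantly in normal directions. The result converges to the model as $h\to0$.

Fix $\lambda\ll\zeta$, and then take $\eta\ll\lambda$. Every point whose original phase was at least $A-\zeta$ lies within $2$ of a source. So all phases are now at most $A-\lambda/4$. The lower bound is preserved up to $O(\eta)+o(1)$, and the homology class is unchanged. The altered volume is $O(h^m)$ per source, which is negligible. Letting $\eta\to0$ gives $v\in\mathcal M([A_-,A-\lambda/4])$, a contradiction. For the lower endpoint use the complex conjugate model. ∎

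*Proof of Proposition 3.1.* Start with $V\in\mathcal M([A_-,A])$, where $A$ and $-A_-$ are positive multiples of $\pi/2$. If $A\ge\pi$, put $B=A-\pi/2$. Lemmas 3.2 and 3.4 give $V+\epsilon(\mu_{B-\pi}+\mu_B)\in\mathcal M([A_-,B])$, and we let $\epsilon\to0$. Repeating this at both ends gives $V\in\mathcal M([-\pi/2,\pi/2])$. Now apply Lemma 3.4 to $V$ itself, with $B=0$, at both ends. ∎

### Making the average phase vanish

For a smooth closed current with $m$-vector field $\tau'$, put
$$\Theta_H=d(J\nabla H\lrcorner\Psi),\qquad\mathcal L_{\tau'}H=\langle\Theta_H,\tau'\rangle .$$
This operator has divergence form, with coefficients linear in $\tau'$. For $\tau'=\tau$,
$$\int_M f\,\mathcal L_\tau H=-\int\langle\nabla^Pf,\nabla^PH\rangle\,dV,$$
where $\nabla^P$ is the gradient along $P$. Since $V$ is strictly positive, $\mathcal L_{\tau'}$ is elliptic and uniformly invertible on functions of mean zero for $\tau'$ near $\tau$.

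**Proposition 3.5.** *For each $\varepsilon>0$ there is a compact smooth family of graded Lagrangians of one class $N_*\alpha$, with $|\theta|<\varepsilon$, whose average measure divided by $N_*$ is a smooth measure $V'$ with the following properties.*

1. *$V'$ is as weakly close to $V$ as we wish.*
2. *Its current $\tau'$ satisfies $\|\tau'-\tau\|_{C^{10}}<\varepsilon$ and $\langle\Psi,\tau'\rangle\equiv0$.*
3. *The density of $\mathrm{pr}_*V'$ lies between positive constants depending only on $V$.*

*Proof.* Take $L_j$ from Proposition 3.1. For small $\eta$ and then large $j$, the current of $KV_{L_j}/N_j$ is smoothly close to $\tau$. Let $T$ be the corresponding closed $m$-form.

A Weinstein neighbourhood of the diagonal associates to each small function $H$ a symplectomorphism $\phi=p_2p_1^{-1}$, where $p_1,p_2:M\to M$ depend pointwise on $dH$. The equation $p_1^*T\wedge p_2^*\Psi=0$ is a second-order scalar equation for $H$. Its left side has integral $\pm\Psi(\alpha)=0$, and its linearisation at $(\tau,H=0)$ is $\pm\mathcal L_\tau$. The implicit function theorem and elliptic regularity give a small smooth solution. The family $\phi\phi_aL_j$ satisfies 1 and 2.

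The measure $\mathrm{pr}_*\phi_\#KV$ is an average of weighted images of $V$ under diffeomorphisms of $\mathcal S$ close to the identity. So 3 holds for it, and hence for $V'$ when $j$ is large. ∎

## 4. A network of sheets

**Conventions.** Constants $c,C$ now depend only on $(M,V)$. We choose a neck size $\delta$, then $\varepsilon\le\delta^{m+1}$ and a family as in Proposition 3.5, then a small $h$, and finally a large sample size $l$. Let $\iota:L\to M$ be a sample of the family. It has class $N\alpha$ with $N=lN_*$. Put $n=Nh^m$.

Lengths and volumes are measured in units of $h$, except in the norms $\mathcal X,\mathcal Y$ of §5. For small $h$, both $M$ and the sheets of $L$ are as flat as we wish on balls of any fixed radius.

Choose a maximal $1$-separated set of *hubs* $x_i\in M$. Call two hubs *neighbours* if their distance is at most $9$.

An ordered pair of planes in $\mathcal S$ at one point is a *Lawlor pair* if in some special unitary frame it is $(\mathbb R^m,\mathrm{diag}(e^{i\varphi_k})\mathbb R^m)$, with $\varphi_k\in(0,\pi)$ and $\sum\varphi_k=\pi$. This is an open condition, since the angle sum of a transverse pair in $\mathcal S$ lies in $\pi\mathbb Z$. It holds for $(P,e^{i\pi/m}P)$.

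**Proposition 4.1.** *There are constants $R_0,\sigma>0$ and a finite set $E$ with the following properties. Each $e\in E$ consists of a point $x_e\in M$ and two "sites" $e_-,e_+\in L$ over it.*

1. *The tangent planes at $(e_-,e_+)$ are within $C\varepsilon$ of a fixed compact set of Lawlor pairs.*
2. *Sites are at least $10\sigma$ apart in $L$, and every point of $L$ is within $C$ of a site.*
3. *There is a bijection between plus sites and minus sites that moves points by at most $C$ in $L$.*
4. *For each site $z$, let $b_z$ be a function of integral $1$, bounded by a constant and supported within $2\sigma$ of $z$. For $q=1,2$ and any function $f$ on $L$, there are numbers $c_i$ with*
$$\int_{\iota^{-1}B(x_i,10)}|f-c_i|^q\le C\mathcal E_i,\qquad n|c_i-c_j|^q\le C(\mathcal E_i+\mathcal E_j)\ \text{ for neighbours},\tag{4.1}$$
*where*
$$\mathcal E_i=\int_{\iota^{-1}B(x_i,R_0)}|df|^q+\sum_{x_e\in B(x_i,R_0)}\Big|\int f(b_{e_+}-b_{e_-})\Big|^q .$$

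*Proof.* The map $P\mapsto e^{i\pi/m}P$ is an isometry of the compact connected fibre of $\mathcal S$. Fix a small $\gamma_0>0$. There is then $k\ge3$ such that any two planes are joined by a chain $P_0,\dots,P_k$ with $P_{j+1}$ within $\gamma_0$ of $e^{i\pi/m}P_j$. Choose $R_0$ so that affine planes meeting $B(0,11)$, with directions within $2\gamma_0$ of consecutive members of such a chain, intersect in $B(0,R_0/3)$.

Let $\mathcal F_i$ be the set of *sheets* at $x_i$: the components of $\iota^{-1}B(x_i,R_0)$ that meet $B(x_i,10)$. They are almost flat discs. For large $l$, Proposition 3.5(3) gives two counts.

- At most $Cn\rho^m$ sheets meet any ball of a given radius $\rho\le10$, with $C$ independent of $\rho$.
- For each $P\in\mathcal S$ at $x_i$, at least $cn$ sheets have direction within $\gamma_0$ of $P$.

Put an expander graph on each $\mathcal F_i$, with degrees bounded above and Cheeger constant bounded below by absolute constants [HLW]. For each edge $\{S,S'\}$ fix a closed chain $P_0,\dots,P_{2k}=P_0$ with $P_0,P_k$ approximating the directions of $S,S'$. A *candidate* for this edge is a cycle of sheets $S_j\in\mathcal F_i$ with $S_0=S$, $S_k=S'$, and every other $S_j$ having direction within $\gamma_0$ of $P_j$. Each crossing $S_j\cap S_{j+1}$ gives a minus site on $S_j$ and a plus site on $S_{j+1}$.

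Choose candidates uniformly at random. For any $z\in L$, the expected number of sites within $10\sigma$ of $z$, summed over all edges, is at most $C\sigma^m$, with $C$ independent of $\sigma$. Indeed, only boundedly many hubs contribute. Such a site requires that $S_j$ contains $z$ and that an adjacent $S_{j'}$ meets $B(\iota z,10\sigma)$. There are three cases.

- If $j\in\{0,k\}$, at most $C$ edges contribute, each with probability at most $C\sigma^m$.
- If $j'\in\{0,k\}$, at most $Cn\sigma^m$ edges contribute, each with probability at most $C/n$.
- Otherwise at most $Cn$ edges contribute, each with probability at most $C\sigma^m/n$.

Similarly, a candidate repeats a sheet or has two of its own sites within $10\sigma$ with probability at most $C(\sigma^m+1/n)<1/2$. Discard such candidates, and replicate the others so that every edge has the same number $Q$ of them.

Say that two candidates conflict if they have sites within $10\sigma$ of each other. Each conflicts with at most $C\sigma^mQ$ others. Fix $\sigma$ so that this is at most $Q/2$. Haxell's theorem [H] says that a graph of maximum degree $\Delta$, partitioned into classes of size at least $2\Delta$, has an independent transversal. So we can select one candidate per edge with no conflicts. Let $E$ consist of their crossings. Then 1–3 hold.

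For 4, let $f_S$ be the mean of $f$ on the sheet $S$, and let $c_i$ be the median of these means over $\mathcal F_i$. Expansion gives
$$\sum_S|f_S-c_i|^q\le C\sum_{\text{edges}}|f_S-f_{S'}|^q .$$
Estimate each term on the right along its cycle, using the Poincaré inequality on each sheet. By 2, each sheet occurs in boundedly many cycles. This proves the first inequality in (4.1). The second follows because the domains for two neighbours overlap in volume at least $cn$. ∎

At each $x_e$ choose a Darboux chart in which the two sheets are exactly the planes of a Lawlor pair, and in which the metric and $\Omega$ are standard up to $O(\varepsilon)$, with derivatives. To obtain it, adjust the tangent planes linearly and then straighten each sheet by a shear. Let $D_z=\{|x|<\sigma\}$ be the disc about the site $z$ in this chart.

Let $G_0=-c|x|^{2-m}$ be the fundamental solution of $\Delta$ on $\mathbb R^m$. Fix a radial cutoff $\chi_0$ equal to $1$ for $|x|\le\sigma/4$ and to $0$ for $|x|\ge\sigma/2$. Identifying top forms with functions, take $b_z=-\Delta(\chi_0G_0)\,dx$ for $x\neq0$. It has integral $1$ and is supported in an annulus. For $a\in\mathbb R^E$ put
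$$Wa=\sum_ea_e(b_{e_+}-b_{e_-}).$$

## 5. The linear estimate

Let $C^k(M)$, for non-integer $k$, denote the Hölder–Zygmund spaces of the *original* metric. We use their standard interpolation and elliptic theory [Ty, Ch. 13]. For vector fields $X$, and for forms or functions $\Theta$, define
$$\|X\|_{\mathcal X}=h^{-1/2}\|X\|_{C^{1/2}}+h^{9/2}\|X\|_{C^{11/2}},\qquad\|\Theta\|_{\mathcal Y}=h^{-1/2}\|\Theta\|_{C^{-1/2}}+h^{9/2}\|\Theta\|_{C^{9/2}}.$$
By interpolation, $h^j|\nabla^{j+1}X|\le C\|X\|_{\mathcal X}$ and $h^j|\nabla^j\Theta|\le C\|\Theta\|_{\mathcal Y}$ for $0\le j\le4$. For an $m$-form, $\iota^*\Theta$ denotes the function $\Theta(TL)$, evaluated on unit $m$-vectors of the original metric.

Choose a partition of unity $\chi_i$ supported in $B(x_i,2)$, with uniformly bounded derivatives and $\int\chi_i\ge c$. Put $\beta_i=\chi_i/\int\chi_i$. Modify $\iota$ within $2\sigma$ of the sites to a map $\kappa$ with bounded derivative that sends $D_{e_\pm}$ to $x_e$. Define the *ambient average* of a function $f$ on $L$, and a norm, by
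$$\mathcal Af=\sum_if_i\beta_i,\qquad f_i=\frac1n\int_L(\chi_i\circ\kappa)f,\qquad\|f\|=\|f\|_{C^{1/2}(L)}+\|\mathcal Af\|_{\mathcal Y}.$$
On $D_{e_-}\cup D_{e_+}$ the operator $\mathcal A$ sees only the total integral of $f$. In particular $\mathcal AW=0$.

**Lemma 5.1.** *(a) If $f=\mathrm{div}\,g$, then*
$$\|\mathcal Af\|_{\mathcal Y}\le C\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|g\|_\infty^{1/2}\big)\quad\text{and}\quad\|\mathcal Af\|_{\mathcal Y}\le C\sup_{L\setminus\bigcup D_z}|g|.$$
*(b) For every $m$-form $\Theta$ we have $\|\iota^*\Theta\|\le C\|\Theta\|_{\mathcal Y}$. Also $\|\iota^*\Psi\|\le C\varepsilon$.*

*Proof.* Let $F$ be a sum, over the hubs, of mean-zero functions bounded by $b$ and supported in $B(x_i,C)$. Then in the original metric $F=\mathrm{div}\,Y$ with $|Y|\le Chb$. Its Littlewood–Paley piece at frequency $\lambda$ is at most $C\min(\|F\|_\infty,\lambda hb)$. Hence
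$$h^{-1/2}\|F\|_{C^{-1/2}}\le C(b\|F\|_\infty)^{1/2}.\tag{5.1}$$
The high-order part of $\|\mathcal Af\|_{\mathcal Y}$ is always at most $C\max|f_i|$.

(a) We have $\mathcal Af=\sum m_{ij}(\beta_i-\beta_j)$, where
$$m_{ij}=-\frac1n\int(\chi_j\circ\kappa)\langle\nabla(\chi_i\circ\kappa),g\rangle .$$
The integrand vanishes on the discs $D_z$. Apply (5.1).

(b) Put $f=\iota^*\Theta$ and $f_i'=n^{-1}\int(\chi_i\circ\iota)f$. Then $\mathcal Af-\sum f_i'\beta_i=\sum m_{ij}(\beta_i-\beta_j)$ with $m_{ij}=n^{-1}\int(\chi_i\circ\kappa)(\chi_j\circ\iota)f$. By (5.1) this has norm at most $C\|f\|_\infty$.

Put $F=\langle\Theta,\tau'\rangle$. As $l\to\infty$ with $h$ fixed, equicontinuity gives, uniformly in $\Theta$,
$$f_i'=\int_M\chi_iF+o(1)\|\Theta\|_{\mathcal Y}.\tag{5.2}$$
Finally, (5.1) applies to $\sum_i(\beta_i\int\chi_iF-\chi_iF)$. Thus
$$\|\mathcal Af\|_{\mathcal Y}\le C(\|f\|_\infty+\|F\|_{\mathcal Y})+o(1)\|\Theta\|_{\mathcal Y}.$$
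This gives the first assertion. For $\Theta=\Psi$ we have $f=\sin\theta$ and $F=0$, which gives the second. ∎

**Proposition 5.2.** *If $\int_Lf=0$, then*
$$\Delta u+\iota^*\Theta_H+Wa=f\tag{5.3}$$
*has a solution with $\|u\|_{C^{5/2}(L)}+\|J\nabla H\|_{\mathcal X}+|a|_\infty\le C\|f\|$. For $f=-W\mathbf 1$ there is a solution bounded by a constant and with $|a|_\infty\le1/4$.*

*Proof.* **The ambient correction.** Solve $\mathcal L_{\tau'}H=\mathcal Af$. Elliptic estimates give $\|J\nabla H\|_{\mathcal X}+\|\Theta_H\|_{\mathcal Y}\le C\|f\|$. Put $\tilde f=f-\iota^*\Theta_H$. We claim that for every function $\varphi$ on $L$,
$$\Big|\int\varphi\tilde f\Big|\le C\|f\|\,\mathcal E,\qquad\mathcal E=\int|d\varphi|+\sum_e\Big|\int\varphi(b_{e_+}-b_{e_-})\Big|.\tag{5.4}$$

Take the numbers $c_i$ for $\varphi$ from (4.1) with $q=1$. Insert the partition $\chi_i\circ\kappa$ in the term containing $f$, and the partition $\chi_i\circ\iota$ in the term containing $\Theta_H$. Replacing $\varphi$ by $c_i$ costs at most $C\|f\|\mathcal E$. By (5.2), what remains is
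$$n\sum_{i,j}f_j(c_j-c_i)\int\chi_i\beta_j\;+\;n\sum_ic_i\epsilon_i,$$
where $\epsilon_i=o(1)\|f\|$ and $\sum\epsilon_i=0$. The first sum involves only neighbours and is bounded by (4.1). For the second, chaining (4.1) gives $n|c_i-c_j|\le C(h)\mathcal E$ for all $i,j$. So it is at most $\|f\|\mathcal E$ once $l$ is large. This proves (5.4).

By Hahn–Banach, (5.4) gives
$$\tilde f=Wa+\mathrm{div}\,g,\qquad|a|_\infty+\|g\|_\infty\le C\|f\|.$$
In particular $\|\mathrm{div}\,g\|_{C^{1/2}}\le C\|f\|$.

**The correction on the sheets.** For $R\ge1$ put
$$u=-\int_0^{R^2}e^{t\Delta}\mathrm{div}\,g\,dt,\qquad f_R=e^{R^2\Delta}\mathrm{div}\,g=\mathrm{div}\,g_R,$$
where $g_R$ is the Hodge heat flow of $g$. Then $\Delta u=\mathrm{div}\,g-f_R$. For small $h$, $L$ is almost flat at scale $R$. Bochner's formula and local parabolic estimates give
$$\|g_R\|_\infty\le2\|g\|_\infty,\qquad\|f_R\|_{C^{1/2}}\le CR^{-1}\|g\|_\infty .$$
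By Lemma 5.1(a), $\|f_R\|\le CR^{-1/2}\|f\|$. The maximum principle and Schauder estimates give $\|u\|_{C^{5/2}}\le CR^2\|f\|$.

We have solved (5.3) with error $f_R$, which has integral zero. Fix $R$ so that $\|f_R\|\le\frac12\|f\|$, and iterate.

By Proposition 4.1(3), $-W\mathbf 1$ is already the divergence of a bounded vector field. So we can first apply the heat step alone, with a larger constant $R'$. This uses no $a$ and leaves an error of norm at most $C/\sqrt{R'}$. Solving for that error gives $|a|_\infty\le1/4$. ∎

## 6. Solving the equation

### Ambient maps

Let $\phi_X(x)=\exp_xX(x)$. It is a diffeomorphism when $\|X\|_{\mathcal X}$ is small.

**Lemma 6.1.** *For a fixed smooth closed form $\Xi$, the form $Q_\Xi(X)=\phi_X^*\Xi-\Xi-d(X\lrcorner\Xi)$ is exact, and $\|Q_\Xi(X)\|_{\mathcal Y}\le C\|X\|_{\mathcal X}^2$ for small $\|X\|_{\mathcal X}$.*

*Proof.* Exactness follows from homotopy invariance. The form $Q_\Xi$ is a smooth function of $(x,X,\nabla X)$ that vanishes to second order in $(X,\nabla X)$. This gives the high-order bound.

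For the low-order bound use fixed coordinates for the original metric, with $\phi_X(x)=x+Y(x)$. Since $|X|\le h^{1/2}\|X\|_{\mathcal X}$, every term of $Q_\Xi$ with an undifferentiated factor is $O(h^{1/2}\|X\|_{\mathcal X}^2)$, which suffices. The other terms are fixed smooth functions times $dY^i\wedge\Xi'$, where $\Xi'$ is closed and $|\Xi'|\le C\|X\|_{\mathcal X}$. If $Y_\rho$ is a mollification of $Y$ at scale $\rho$, then
$$dY^i\wedge\Xi'=dY_\rho^i\wedge\Xi'+d\big((Y^i-Y_\rho^i)\,\Xi'\big).$$
So the piece at frequency $1/\rho$ is at most $C\rho^{-1/2}\|Y\|_{C^{1/2}}\|\Xi'\|_\infty$. The $C^{-1/2}$ norm is therefore at most $Ch^{1/2}\|X\|_{\mathcal X}^2$. ∎

### Inserting the necks

Each Lawlor pair is asymptotic to an embedded special Lagrangian, the Lawlor neck [La; J]. For suitable $a_k>0$ it is
$$\Big\{\big(x_ke^{i\psi_k(y)}\sqrt{a_k^{-1}+y^2}\big)_{k}:y\in\mathbb R,\ x\in S^{m-1}\Big\},\qquad\psi_k(y)=\int_{-\infty}^y\frac{a_k|t|\,dt}{(1+a_kt^2)\sqrt{\prod_j(1+a_jt^2)-1}} .$$
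It avoids $0$ and is invariant under $z\mapsto-z$. The leading term of $\psi_k'$ at infinity is a multiple of $|y|^{-m-1}$ independent of $k$. So, suitably scaled, its two ends are the graphs of $J\nabla$ of potentials $G_0+O(|x|^{-m})$ and $-G_0+O(|x|^{-m})$, over the first and second plane respectively.

For $t\in[-\frac12,\frac12]^E$, scale the neck at $x_e$ by $\delta(1+t_e)^{1/m}$ and cut off its potentials by $\chi_0$. Replace $D_{e_-}\cup D_{e_+}$ by the result. This gives a Lagrangian immersion $\iota_t:\Sigma_t\to M$ of class $N\alpha$. It is connected, by (4.1) applied to the indicator function of a component.

The forms $b_z$, and so $W$, transfer to $\Sigma_t$ by the graph parametrisations. We define $\mathcal A$ on $\Sigma_t$ by letting $\kappa$ collapse each neck to $x_e$. By Stokes' theorem,
$$\mathcal A\iota_t^*\Theta=\mathcal A\iota^*\Theta\quad\text{for closed }\Theta.\tag{6.1}$$

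Let $r=|z|$ in the neck charts, extended to be comparable to $\sigma$ elsewhere. Then $r\ge c\delta$. Let $\|\cdot\|_{k,\nu}$ be the supremum of $r^{-\nu}$ times the scale-invariant $C^k$ norm on balls of radius $cr$. For potentials $u$ and right-hand sides $f$ on $\Sigma_t$, put
$$\|u\|=\|u\|_{5/2,\,-1/2},\qquad\|f\|=\|f\|_{1/2,\,-5/2}+\|\mathcal Af\|_{\mathcal Y}.$$
The expansion of the ends, (6.1) and Lemma 5.1(b) give
$$\iota_t^*\Psi=\delta^mW(\mathbf 1+t)+f_t,\qquad\|f_t\|\le C(\delta^{m+2}+\varepsilon).\tag{6.2}$$

**Lemma 6.2.** *For small $\delta$, Proposition 5.2 holds on $\Sigma_t$ in these norms, uniformly in $t$, with $1/3$ in place of $1/4$.*

*Proof.* On a minimal $m$-fold in Euclidean space,
$$\Delta r^{-1/2}=-\tfrac12\big(m-\tfrac52|\nabla r|^2\big)r^{-5/2}\le-\tfrac14r^{-5/2}.$$
With a smaller constant this persists on our necks. By the maximum principle and Schauder estimates, the Dirichlet solution of $\Delta u_e=f$ on the neck $e$ satisfies $\|\chi_0u_e\|\le C\|f\|$.

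The form $f'=f-\sum\Delta(\chi_0u_e)$ vanishes on the inner part $r\le\sigma/4$ of each neck, and $\mathcal Af'=\mathcal Af$. Regard it as a form on $L$ and solve (5.3) there, obtaining $(u',H,a)$.

Transfer $u'$ to $\Sigma_t$ after cutting it off between $r=\delta^{1/2}$ and $r=2\delta^{1/2}$. The resulting error in the equation is supported in the necks. By Stokes' theorem its integral over each neck is zero, so $\mathcal A$ kills it. It is $O(r^{-2})\|f\|$ for $r\le2\delta^{1/2}$. Elsewhere it is $O((\delta/r)^mr^{-2})\|f\|$, since the slope of the neck is $O((\delta/r)^m)$. The same bounds hold in scale-invariant Hölder norms. So the error has norm at most $C\delta^{1/4}\|f\|$, and we iterate.

For $f=-W\mathbf 1$, begin by transferring the special solution from Proposition 5.2. ∎

### The fixed point

The second fundamental form of $\iota_t$ is $O(1/r)$, with corresponding bounds on derivatives. The usual construction of Weinstein neighbourhoods, by the normal exponential map and Moser's argument, is local and scale-invariant. It gives immersed neighbourhoods of fibre radius $cr$, with uniform scale-invariant bounds, depending continuously on $t$. Let $\iota_{t,u}$ be the graph of $du$, with first variation $J\nabla u$. Identify the $\Sigma_t$ with $\Sigma_0$, continuously in $t$, so that the weighted norms are uniformly equivalent.

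Let $C_*-1$ be a bound for the special solution in Lemma 6.2, and put
$$\mathcal K=\{(t,u,X):|t|_\infty\le\tfrac12,\ \|u\|\le C_*\delta^m,\ \|X\|_{\mathcal X}\le C_*\delta^m\}.$$
This set is convex, and compact in the $C^2$ topology. On $\mathcal K$,
$$|\nabla^2u|+|\nabla u|/r\le C\delta^{m-5/2}\le C\delta^{1/2}.\tag{6.3}$$

Write
$$\iota_{t,u}^*\phi_X^*\Psi=\delta^mW(\mathbf 1+t)+\Delta u+\iota_t^*d(X\lrcorner\Psi)+\mathcal R(t,u,X),$$
where
$$\mathcal R=f_t+\iota_t^*Q_\Psi(X)+q,\qquad q=(\iota_{t,u}^*-\iota_t^*)\phi_X^*\Psi-\Delta u .$$
The linearisation of $u\mapsto\iota_{t,u}^*\Psi$ is $\mathrm{div}(\cos\theta\,\nabla u)$, and $\theta=O(\delta^m)$. Taylor expansion at scale $r$ gives
$$\|q\|_{1/2,-5/2}\le C\big(\delta^m+\|X\|_{\mathcal X}+\delta^{-5/2}\|u\|\big)\|u\|.$$
By the homotopy formula $q$ is the divergence of a vector field that is $O(\delta^{2m})$ outside the necks. So $\|\mathcal Aq\|_{\mathcal Y}\le C\delta^{2m}$, as in Lemma 5.1(a). Together with (6.1), (6.2) and Lemmas 5.1(b) and 6.1, this yields
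$$\|\mathcal R\|\le C\delta^{m+1/2}\quad\text{on }\mathcal K .$$
Also $\int\mathcal R=0$, because $\Psi(\alpha)=0$.

To each $(t,u,X)\in\mathcal K$ associate the set of $(t',u',X')\in\mathcal K$ satisfying the linear equations
$$d(X'\lrcorner\omega)=-Q_\omega(X),\qquad\delta^mW(\mathbf 1+t')+\Delta u'+\iota_t^*d(X'\lrcorner\Psi)=-\mathcal R(t,u,X),$$
where the operators are those of $\Sigma_t$. This correspondence has convex values and closed graph.

Its values are nonempty. Let $\mathsf G$ be the Hodge Green operator of $M$, and define $X''\lrcorner\omega=-d^*\mathsf GQ_\omega(X)$. Then $\|X''\|_{\mathcal X}\le C\delta^{2m}$, and every $X'=X''+J\nabla H$ solves the first equation. By Lemma 6.2, the second is solved by taking $(u',H,\delta^mt')$ to be $\delta^m$ times the special solution plus a correction of size $O(\delta^{m+1/2})$. For small $\delta$ the result lies in $\mathcal K$.

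The Kakutani–Fan–Glicksberg theorem gives a fixed point. At it,
$$\phi_X^*\omega=\omega,\qquad\iota_{t,u}^*\phi_X^*\Psi=0 .$$
So $\Sigma=\phi_X\circ\iota_{t,u}$ is a connected special Lagrangian immersion of phase zero and class $N\alpha$. It is $C^{1,1/2}$ and minimal, hence smooth after reparametrisation.

As $\delta\to0$, the region $r\le\delta^{1/2}$ has vanishing relative volume, and elsewhere the tangent planes differ from those of $L$ by $o(1)$. So $V_\Sigma/N$ can be made arbitrarily close to $V$. This proves Theorem C apart from the statements about self-intersections.

## 7. Self-intersections

Take a sequence of these solutions with $\delta\to0$, $n\to\infty$, and the sheets becoming flat.

**Proposition 7.1.** *For all but finitely many terms the following holds. If $p_j$ are two or three distinct points of $\Sigma$ with the same image in $M$, then evaluation of harmonic $1$-forms at these points is onto $\bigoplus T^*_{p_j}\Sigma$.*

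*Proof.* Suppose not. We pass to subsequences freely. There are vectors $v_j\in T_{p_j}\Sigma$, not all zero, with $\sum\xi(v_j)=0$ for all harmonic $\xi$. Let $w$ be the potential of these dipoles, defined by $\int\langle dw,df\rangle=\sum df(v_j)$ for all smooth $f$. By Hodge decomposition the same identity holds with any closed form in place of $df$. Hence:

> **(F)** $\nabla w$ has zero flux through every closed cooriented hypersurface avoiding the poles $p_j$.

By (6.3) and the bound on $X$, each neck is embedded, and its metric is $o(1)$-close to the model in scale-invariant $C^{1/2}$. So each neck contains at most one pole, and the poles stay a definite distance apart in $\Sigma$.

Call a pole *deep* if $r(p_j)\to0$, and *ordinary* if $r(p_j)$ is bounded below. Let $U$ be the union of the regions $\{r<\sigma/4\}$ in necks with a deep pole and of small disjoint balls of fixed radius about the ordinary poles. By unique continuation we can normalise so that
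$$\int_{\Sigma\setminus U}|dw|^2+\sum_{\text{ordinary}}|v_j|^2=1.\tag{7.1}$$

**Step 1: the energy is bounded near $\partial U$.** Let $p$ be a deep pole with vector $v$, and put $r_p=r(p)$. Let $e(k)$ be the energy of $w$ on the two annuli $2^kr_p\le r\le2^{k+1}r_p$. For $k\ge k_0$, a large constant, these annuli are nearly flat. We have the Caccioppoli inequality
$$\int_{\{r\le2^kr_p\}\setminus B(p,cr_p)}|dw|^2\le C\big(e(k)+r_p^{-m}|v|^2\big).\tag{7.2}$$
To see this, subtract from $w$ a local dipole potential cut off in $B(p,cr_p)$. Test the equation with the difference, interpolated across each annulus to its mean there. The boundary terms vanish by (F). The same argument bounds the energy near $\partial U$ for ordinary poles.

Put $\tilde e(k)=2^{(m+1)k}e(k)$. On flat annuli, separation of variables writes $\tilde e(k)$ as a sum of terms $c_j2^{jk}$ with $c_j\ge0$ and $j$ odd. Thus $\tilde e(k-1)+\tilde e(k+1)\ge\frac52\tilde e(k)$. By compactness, $\tilde e$ is convex on nearly flat annuli. This is the usual three-annulus argument.

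Suppose $\tilde e$ decreases on intervals $[k_0,k_1]$ with $k_1\to\infty$. Rescale so that $r_p=1$, and renormalise so that $e(k_0)+|v|^2=1$. By (7.2) we get a limit with the same normalisation, on a Lawlor neck or on two separate planes. In the second case the singularities at the origin have finite energy and are removable. The limit satisfies $|dw|=O(r^{-m-1/2})$ at infinity.

Linear functions on $\mathbb C^m$ are harmonic on the limit. They have zero flux through each end, by the symmetry $z\mapsto-z$. Green's formula with these functions gives $v=0$. Integration by parts then gives $dw=0$, contradicting the normalisation.

So $\tilde e$ is nondecreasing from some bounded index on. By (7.1), the energy is then bounded on every region $\{r\ge c\}$ of this neck.

It follows that $dw$ converges uniformly near $\partial U$. By (F), the energy outside $U$ is a sum of integrals of $(w-c)\partial_\nu w$ over the components of $\partial U$, with an arbitrary constant $c$ on each. Therefore (7.1) implies that *the limit of $dw$ is not identically zero near $\partial U$*.

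**Step 2: matching across necks.** In a neck without a pole, the ranges of $w$ on the two spheres $r=\rho$ intersect. Otherwise a regular level set between those ranges would have nonzero flux, contrary to (F).

Regard $w$ as a function on $L$ by extending it over the inner parts of the discs $D_z$ with comparable energy. For a neck without a pole, the preceding remark and interior estimates bound $|\int w(b_{e_+}-b_{e_-})|^2$ by a constant times the energy on that neck.

Centre coordinates at $\iota_{t,u}(p_1)$. Apply (4.1) with $q=2$ at the hubs farther than $2R_0$ from the centre. For these hubs,
$$\sum_i\int_{\iota^{-1}B(x_i,10)}|w-c_i|^2\le C,\qquad|c_i-c_j|^2\le C/n\ \text{ for neighbours}.$$
Since $n\to\infty$, we can subtract one constant from $w$ so that $c_i\to0$ for all such hubs at bounded distance from the centre.

**Step 3: the limit vanishes.** Pointed limits of $L$ at bounded distance from the centre are affine planes in $\mathbb C^m$. Each carries a $C$-dense discrete set of sites. Call such a plane *exceptional* if it carries an ordinary pole, or a site of a neck containing a pole. There are at most six exceptional planes. We take limits on these and on the countably many planes joined to them by necks.

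On each plane the limit of $w$ is harmonic away from the poles and the sites of necks containing them, since the other sites are removable. By Step 2 it is square-integrable near infinity. So it vanishes on every non-exceptional plane. Letting $\rho\to0$ in Step 2 shows that its values agree at the two sites of any neck without a pole.

Two planes joined by a neck meet in one point, so at most one neck joins them. Hence on an exceptional plane the limit vanishes at all but finitely many sites. If it were not identically zero, the leading term of its expansion at infinity would make it nonzero on the far part of an open cone. That region contains infinitely many sites. So the limit vanishes on the exceptional planes too, contradicting Step 1. ∎

*End of the proof of Theorem C.* By McLean's theorem [M], the special Lagrangian deformations of $\Sigma$ form a manifold $\mathcal B$ whose tangent space is the space of harmonic $1$-forms. Shrink $\mathcal B$. By Proposition 7.1 and compactness, the evaluation maps from $\mathcal B\times\{\text{distinct }k\text{-tuples in }\Sigma\}$ to $M^k$ are transverse to the diagonal $M\subset M^k$ for $k=2,3$. By Sard's theorem, a generic member of $\mathcal B$ has only transverse double points. It has no triple points because $3m<4m$.

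If $m=3$, a transverse pair of phase-zero planes has angle sum $\pi$ or $2\pi$, so it is a Lawlor pair in one of its two orders. By the theorem of Lee [Le] and Joyce [J, §9], a closed connected immersed special Lagrangian threefold with only transverse double points is a limit of embedded ones, obtained by inserting small Lawlor necks at those points; see also [I, Theorem 1.1]. These are connected, homologous to the immersed one, and converge to it as varifolds. This proves Theorem C, and with it Theorems A and B. ∎
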